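\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\begin{document}

\title[Polynomial bounds for quantum percolation]{Polynomial Localization Length and Subballistic Transport for Quantum Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the adjacency operator of Bernoulli bond percolation on $\bbZ^d$ with an arbitrary parameter $p<1$. We prove that the averaged conductance per channel of a bar decays like a power of its length, uniformly in its width. It follows that the localization length of a strip is at most polynomial in the width, that wave packets on $\bbZ^d$ spread with an exponent smaller than one, and that planar wedges with a small power-law opening carry no absolutely continuous spectrum. The proof replaces spectral averaging by finite dangling graphs whose reflection phases are equidistributed to precision $1/N$ and which occur with probability polynomial in $1/N$.
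\end{abstract}

\maketitle

\section{Introduction}

This paper shows that purely geometric disorder obstructs quantum transport at a polynomial rate, however weak the disorder is. The model is quantum percolation. Every edge of $\bbZ^d$, $d\geq2$, is open with probability $p\in(0,1)$, independently of the others. For $D\subset\bbZ^d$ we set
\[
(A^D_\omega f)(x):=\sum_{y\in D:\ \{x,y\}\text{ is open}}f(y),\qquad f\in\ell^2(D),
\]
and we write $A_\omega$ if $D=\bbZ^d$. Intervals in the description of lattice sets are intervals of integers, and a \emph{layer} is a set on which $x_1$ is constant. Let $t_{L,W}(E)$ be the norm of the block of $(A^D_\omega-E)^{-1}$ between the first and the last layer of $D=[1,L]\times[1,W]^{d-1}$.

\begin{theorem}\label{main}
Let $d\geq 2$ and $p\in(0,1)$.

$(i)$ For Lebesgue almost every $E\in(-2d,2d)$ there exist $\beta,W_0<\infty$ such that
\[
\bbP\big(t_{L,W}(E)>e^{-L/W^{\beta}}\big)\leq L^{-1}\qquad\text{for all }W\geq W_0,\ L\geq W^\beta .
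\]

$(ii)$ There is an open set $\cO\subset(-2d,2d)$, with $(-2d,2d)\setminus\cO$ countable, such that for every $\chi\in C_c^\infty(\cO)$ there exist $\theta<1$ and $C<\infty$ with
\[
\frac2T\int_0^\infty e^{-2t/T}\,\bbE\sum_{y\in\bbZ^d}|y|\,\big|\langle\delta_y,e^{-itA_\omega}\chi(A_\omega)\delta_0\rangle\big|^2dt\leq CT^{\theta},\qquad T\geq1 .
\]

$(iii)$ Let $d=2$. Then $\beta$ and $\theta$ depend only on $p$. Moreover, there is $\gamma=\gamma(p)>0$ with the following property. If $\varphi\geq0$ is nondecreasing, $\varphi(x)=O(x^\gamma)$, and $D=\{x_1\geq0,\ 0\leq x_2\leq\varphi(x_1)\}$, then almost surely $A_\omega^D$ has no absolutely continuous spectrum.
\end{theorem}

These are interference effects. For $d=2$ and $p>1/2$, open paths cross the strip over lengths exponential in $W$. If $\varphi(x)/\log x\to\infty$, the wedge has percolation threshold $1/2$, see \cite{Gr}. If in addition $\varphi(x)=x^{o(1)}$, it therefore has an infinite cluster for all $p>1/2$ and absolutely continuous spectrum for no $p<1$.

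The model goes back to \cite{dGLM,KE}. For its density of states see \cite{BSV}, and for its version on trees see \cite{BO}. Scaling theory \cite{AALR} predicts localization in the plane for every $p<1$, although some numerical studies report a transition \cite{DN}. The basic obstacle is that the disorder is discrete, so that spectral averaging is not available. Our starting point is the work of Damanik and Sukhtaiev \cite{DS}, continued in \cite{DFS}, which overcomes this obstacle for radial trees with random branching numbers by a reduction to products of random $2\times2$ matrices. Products of larger matrices give localization for singular potentials on each fixed strip \cite{KLS,MS}, with no control of the localization length. For potentials with a density, Bourgain \cite{Bo} bounded that length by $\exp(CW\log^4W)$; see also \cite{BGV}. Polynomial bounds are known for band and block matrices with continuously distributed entries, e.g.\ \cite{Sch,Y}. On $\bbZ^d$, localization for Bernoulli potentials is known near the spectral edges \cite{DiSm,LLZ}. Finally, the recent preprint \cite{O} obtains pure point spectrum on $\bbZ^2$ at every disorder for uniformly distributed potentials. We know of no earlier polynomial bound of the type $(i)$ or $(ii)$ for a nearest-neighbor model with arbitrarily weak discrete disorder.

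All three assertions come from one estimate. If $g(E)$ is the conductance of a bar of length $L$ and width $W$, placed between arbitrary absorbing systems, then for every compact interval $I\subset\cO$,
\begin{equation}\label{ohm}
\int_I\bbE\,g(E)\,dE\leq C\,W^{d-1}L^{-c}.
\end{equation}
The exponent $c>0$ that we obtain is small and depends on $p$. We do not reach Ohm's law, $c=1$, and the case of the full plane remains open.

We take from \cite{O} the Dirichlet energy of a scattering matrix, the identity \eqref{energy} for closing an absorbing site, and the plan of replacing rare local configurations by absorbers. Related ideas are B\"uttiker's probes \cite{Bu} and the interpolation of Cauchy potentials in \cite{Sa}. The comparison in \cite{O} uses continuously distributed closing values. Three ingredients make it work for discrete disorder. First, closing with one of $N$ well spread phases costs at most $16/N$, even at a resonance (Lemma \ref{close}). Second, such phases are produced by lattice graphs with $O(\log N)$ vertices (Theorem \ref{gadget}). Third, sparse absorbers placed at random screen all but a polynomially small fraction of the channels (Steps 3 and 4 in the proof of Theorem \ref{bar}).

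\section{Scattering on Finite Graphs}

In this section $D\subset\bbZ^d$ is finite, $H$ is the adjacency matrix of some set of lattice edges in $D$ plus a real diagonal matrix, and $\Gamma\geq0$ is diagonal. The sites with $\Gamma_j>0$ are called \emph{ports}. Put
\[
G(z):=(H-i\Gamma-z)^{-1},\qquad S:=1+2i\,\Gamma^{1/2}G(E)\Gamma^{1/2},\quad E\in\bbR,
\]
where $S$ is indexed by the ports. A vector in the kernel of $H-i\Gamma-E$ vanishes at every port, as one sees by taking imaginary parts. It is therefore an eigenvector of $H$, and of any matrix obtained from $H$ by changing the diagonal at the ports. Whenever $S$ appears we assume that $G(E)$ exists. Since $G=G^\top$ and $\Im G=G^*\Gamma G$, the matrix $S$ is symmetric and unitary. For $f:D\to[0,1]$ let
\[
Q(S):=\frac12\sum_{j,k}|S_{jk}|^2(f_j-f_k)^2 .
\]
To \emph{close} a port $a$ with $\Gamma_a=1$ \emph{with the value} $v\in\bbR$ means to replace the diagonal term $-i$ at $a$ by $v$. Let $\cA_1,\dots,\cA_N$ be the open arcs into which the $N$-th roots of unity divide the unit circle.

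\begin{lemma}\label{close}
Suppose that $(v_j+i)/(v_j-i)\in\cA_j$ for $1\leq j\leq N$. Let $S^{(j)}$ be the scattering matrix after the port $a$ is closed with the value $v_j$. Then
\[
\frac1N\sum_{j=1}^NQ(S^{(j)})\leq Q(S)+\frac{16}N .
\]
\end{lemma}

\begin{proof}
Let $b=S_{aa}$, let $u$ be the rest of the column $a$ of $S$, and let $S_0$ be $S$ without the row and column $a$. If $u=0$, closing $a$ does not change $Q$. Otherwise $\|u\|^2=1-|b|^2>0$. By the rank-one resolvent formula, closing with the value $v$ gives
\[
S_\zeta=S_0+\rho\,uu^\top,\qquad \rho=\frac{\zeta}{1-\zeta b},\quad \zeta=\frac{v+i}{v-i}.
\]
Let $F$ be the diagonal matrix with entries $f_j-f_a$, $j\neq a$. By unitarity, $Q(S)=\tr(F^2-FS_0FS_0^*)$ and $Q(S_\zeta)=\tr(F^2-FS_\zeta FS_\zeta^*)$. Hence
\begin{equation}\label{energy}
Q(S_\zeta)-Q(S)=-2\Re\big(\rho\,u^\top FS_0^*Fu\big)-|\rho|^2(u^*Fu)^2 .
\end{equation}
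Denote the right-hand side by $\Phi(\zeta)$, $|\zeta|=1$. The mean of $\rho$ over the circle is zero, so the mean of $\Phi$ is at most zero.

We have $\|u\|^2\rho=\xi+\bar b$, where $\xi=(\zeta-\bar b)/(1-\zeta b)$ runs once around the unit circle when $\zeta$ does. The numbers $w_1=u^\top FS_0^*Fu/\|u\|^2$ and $w_2=(u^*Fu)^2/\|u\|^4$ have modulus at most one, and
\[
\Phi=\text{const}-2\Re\big(\xi(w_1+bw_2)\big).
\]
Thus $\Phi$ has total variation at most $16$. A Riemann sum with one point in each $\cA_j$ differs from the mean by at most $16/N$.
\end{proof}

For integers $s\leq t$ let
\[
T(s,t):=\sum_{j_1\leq s,\ k_1>t}|S_{jk}|^2,\qquad \iota_s(x):=\sum_{j_1\leq s}\Gamma_j|G(x,j;E)|^2 .
\]

\begin{lemma}\label{cut}
Let $s\leq u\leq t$. Then $T(s,t)$ is at most the number of edges between the layers $u$ and $u+1$. Moreover,
\begin{equation}\label{flux}
T(s,t)\leq2\sum_{x:\ x_1\in\{u,u+1\}}\min\{1,\iota_s(x)\}.
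\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto $\{x_1\leq u\}$. From $[\Pi,G]=-G[\Pi,H]G$ and symmetry, the off-diagonal blocks of $G$ and of $H$ have the same rank. The first claim follows because blocks of $S$ are contractions.

Let $B$ be the block of $S$ from $\{j_1\leq s\}$ to $\{k_1>t\}$. For $\phi$ in its domain, $\psi=G\Gamma^{1/2}\phi$ solves $(H-i\Gamma-E)\psi=0$ on $\{x_1>u\}$. Multiplying by $\bar\psi$, summing over this set and taking imaginary parts, we get
\[
\|B\phi\|^2\leq4\sum_{x_1>u}\Gamma_x|\psi(x)|^2=4\Im\sum_{x_1=u,\ y_1=u+1}\overline{\psi(y)}H_{yx}\psi(x)\leq2\sum_{x_1\in\{u,u+1\}}|\psi(x)|^2 .
\]
Let $Z$ be the set of sites of these two layers with $\iota_s>1$, and let $P$ be the projection onto $\{\phi:\psi|_Z=0\}$. Then $\|B(1-P)\|_{HS}^2\leq|Z|$. Summing the last display over an orthonormal basis of the range of $P$, we bound $\|BP\|^2_{HS}$ by twice the sum of $\iota_s$ over the remaining sites of the two layers.
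\end{proof}

For $U\subset D$ we write $\|G\|_U:=\max_{x,y\in U}|G(x,y)|$. The following facts are standard.

\begin{lemma}\label{avg}
With $C$ depending only on $d$, the following statements hold.

$(i)$ $\int_{E_0-\delta}^{E_0+\delta}\|G(E)\|_U^{1/2}dE\leq C\delta|U|^2\|G(E_0+i\delta)\|_U^{1/2}$ for all $\delta>0$. In particular, $\int_{-2d}^{2d}|G(x,y;E)|^{1/2}dE\leq C$.

$(ii)$ If $\delta\leq1/2$ and the points $E_k\in[-2d,2d]$ are $\delta$-separated, then $\delta\sum_k\|G(E_k+i\delta)\|_U\leq C|U|^2\log(1/\delta)$.

$(iii)$ \cite{CT} If $\delta\leq1$, then $\|e^{\delta|\cdot-y|/8d}\,G(E+i\delta)\delta_y\|\leq2/\delta$.
\end{lemma}

\begin{proof}
By polarization it suffices in $(i)$ and $(ii)$ to treat the Herglotz functions $h(z)=\langle\phi,G(z)\phi\rangle$, $\phi=\delta_x\pm\delta_y$. Then $|h|^{1/2}\leq\sqrt2\,\Re(-ih)^{1/2}$, and the right-hand side is a nonnegative harmonic function. This gives $(i)$. Next, $|h(z)|\leq\int|t-z|^{-1}d\mu(t)$ with $\mu(\bbR)=\|\phi\|^2$, which gives $(ii)$. Conjugation by the weight in $(iii)$ changes $H$ by an operator of norm at most $\delta/2$.
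\end{proof}

\section{Dangling Graphs with Prescribed Reflection Phases}

For a finite rooted graph, let $m(E)$ be the diagonal entry at the root of the resolvent of its adjacency matrix. For the empty graph $m=0$. By the Schur complement formula, joining the root to a site $x$ by an edge has the effect of the potential $v=-m(E)$ at $x$. We identify $\bbR\cup\{\infty\}$ with the unit circle by
\[
m\mapsto\frac{m-i}{m+i}=\frac{v+i}{v-i},
\]
and lengths and derivatives refer to arc length.

\begin{theorem}\label{gadget}
There are an open set $\cO\subset(-2d,2d)\setminus\{0\}$, with $(-2d,2d)\setminus\cO$ countable, and a constant $C_0$, both depending only on $d$, with the following property. For every compact interval $I\subset\cO$ there exist $w,N_0$ such that for $N\geq N_0$ and every interval $I'\subset I$ of length at most $N^{-2}$ one can find connected subgraphs $X_1,\dots,X_N$ of $[0,\infty)\times[0,w]^{d-1}$ such that

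$1)$ $X_j$ has at most $C_0\log N$ vertices, and the origin is a leaf of $X_j$;

$2)$ the graph $X_j\setminus\{0\}$, rooted at the neighbor of the origin, has $m(E)\in\cA_j$ for all $E\in I'$.
\end{theorem}

A \emph{bead} is a finite connected subgraph of $[1,\ell]\times[0,\infty)^{d-1}$ containing the entrance $(1,0)$ and the exit $(\ell,0)$. If a rooted graph is joined to the exit by an edge and the entrance is taken as the new root, then $m$ is replaced by
\begin{equation}\label{mob}
h(m)=a+\frac{b^2m}{1-a'm}.
\end{equation}
Here $a,a',b$ are the entries of the resolvent of the bead at the entrance, at the exit, and between the two. Concatenation of beads corresponds to composition of their maps. We use a bead only near energies at which $h$ extends to an analytic family of orientation preserving M\"obius maps of the circle. A single vertex carrying a pendant path with $0$, $1$ or $2$ vertices gives
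\[
h_0(m)=\frac{-1}{E+m},\qquad h_1(m)=h_0\Big(m-\frac1E\Big),\qquad h_2(m)=h_0\Big(m-\frac{E}{E^2-1}\Big).
\]

\begin{lemma}\label{cantor}
There are $\lambda\in(0,1)$ and a finite list of pairs of beads, lying in the rows $x_2\in\{0,1,2\}$ of the $(x_1,x_2)$-plane, with the following property. For all but finitely many $E_0\in(0,2d)$ there are a pair $(f_0,f_1)$ in the list and a closed arc $U$ such that, for all $E$ near $E_0$:

$1)$ $f_0,f_1$ map $U$ into its interior, have derivative at most $1/2$ on $U$, and have distinct fixed points $a_0,a_1\in U$;

$2)$ if $J\subset U$ is the arc between $a_0$ and $a_1$, and $f$ is any composition of $f_0$'s and $f_1$'s, then $\lambda|f(J)|\leq|ff_i(J)|\leq\frac12|f(J)|$ for $i=0,1$.
\end{lemma}

\begin{proof}
Fix $E_*\in[0,2d]$. We first find a bead $h$ that is hyperbolic at $E_*$. If $E_*=0$, take the $6$-cycle bounding $[1,2]\times[0,2]$, for which $h(m)=m/4$. If $0<E_*<2$, then $h_0$ is elliptic, so the closure of the semigroup generated by $h_0,h_1$ contains $h_0^{-1}$. It then contains $h_0(h_0^{-1}h_1)^k$, whose trace is $E_*-k/E_*$. Hence some word in $h_0,h_1$ is hyperbolic. If $E_*=2$, take $h_0^8h_1$, which has trace $-5/2$. If $E_*>2$, take $h_0$.

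Let $a^+,a^-$ be the attracting and repelling fixed points of $h$. Next we find a bead $g$ such that $g(a^+)\neq a^-$ at $E_*$, and $g(a^+)\neq a^+$ at all nearby $E\neq E_*$. If $E_*<2$, one of $h_0,h_0^2$ will do, because $h_0$ has no real fixed point for $|E|<2$ and $h_0^2$ has none for $0<|E|<2$. If $E_*\geq2$, then $a^+\neq\infty$, so $h_0,h_1,h_2$ send $a^+$ to three different points, and one of these is neither $a^+$ nor $a^-$.

For large $k$, the maps $f_0=h^k$ and $f_1=h^kgh^k$ contract a small arc $U$ around $a^+(E_*)$ into its interior, uniformly for $E$ near $E_*$. Their fixed points differ for $E\neq E_*$. By the usual bounded distortion argument, the derivative of any composition of these maps varies on $U$ by at most a fixed factor. Replacing $f_0,f_1$ by high powers, we obtain $1)$ and $2)$ on a punctured neighborhood of $E_*$, with one value of $\lambda$. Compactness of $[0,2d]$ finishes the proof.
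\end{proof}

\begin{proof}[Proof of Theorem \ref{gadget}]
Since our graphs are bipartite, $m(-E)=-m(E)$, and it suffices to consider positive energies. We prove the assertion for a small closed neighborhood $I_0$ of each $E_0\in(0,2d)$ outside a countable set. Then $\cO$ is the union of the interiors of the intervals $\pm I_0$. Constants denoted by $C$ may depend on $E_0$.

{\bf Step 1.} We reach all points of some arc, by the method of Hall \cite{Ha} for sums of Cantor sets. Let $f_0,f_1,J$ be as in Lemma \ref{cantor}. We call the arcs $f(J)$ cylinders, and $ff_0(J),ff_1(J)$ the children of $f(J)$. Each endpoint of a cylinder belongs to one of its children. Put $K=\lceil16/\lambda\rceil$. Take a path of $3K-2$ vertices in the direction $e_2$, rooted at its lowest vertex. To the vertex at height $3(i-1)$, $1\leq i\leq K$, attach a chain of beads in the direction $e_1$. The chains are disjoint. If they have the values $m_1,\dots,m_K$, the root has a value $F(m_1,\dots,m_K)$, given by a continued fraction.

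Choose $m_K,\dots,m_1$ successively in the infinite limit set of $(f_0,f_1)$ at $E_0$, so that they and all intermediate values of the continued fraction are finite. Each choice excludes only finitely many points. At this point $F$ is smooth, with partial derivatives $d_i>0$. Take small cylinders $J_i\ni m_i$, and put $l_i=d_i|J_i|$. By repeatedly replacing the cylinder with the largest $l_i$ by a child, we achieve $\min l_i\geq\lambda\max l_i$. Keeping the words that define these cylinders, and taking $I_0$ small, we have the following for all $E\in I_0$. On a fixed neighborhood of the box $\prod J_i$ one has $d_i/2\leq\partial_iF\leq2d_i$, the image $F(\prod J_i)$ contains a fixed open arc $\mathcal V$, and
\begin{equation}\label{bal}
\min l_i\geq\tfrac\lambda2\,l,\qquad l:=\max l_i .
\end{equation}

The image of a box satisfying \eqref{bal} is an arc of length at least $K\lambda l/4\geq4l$. Replace a cylinder with $l_i=l$ by one of its children. For one child the image keeps its lower endpoint, for the other it keeps its upper endpoint, and in both cases it is shortened by at most $2l$. So the two new images cover the old one. Property \eqref{bal} is preserved, and $K$ such steps at least halve $l$.

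Thus, given $E\in I_0$ and $y\in\mathcal V$, after $Kk$ steps we obtain compositions $f^{(1)},\dots,f^{(K)}$ such that $F(f^{(1)}(a_0),\dots,f^{(K)}(a_0))$ is within $C2^{-k}$ of $y$. One of the values $m_*=0$, $m_*=-1/E$, which belong to the empty graph and to a single vertex, is not the repelling point of $f_0$ at $E_0$. Replacing $a_0$ by $f_0^k(m_*)$, we get a finite graph whose value is within $C2^{-k}$ of $y$. It has at most $C_1k+C$ vertices, where $C_1$ depends only on $d$. Since $f_0,f_1$ contract $U$, for large $k$ the value of this graph is a $C$-Lipschitz function of the energy on $I_0$.

{\bf Step 2.} We move $\mathcal V$ around the circle. Exhaust the lattice graph $[0,\infty)^{d-1}$ by connected graphs $Z_0=\{0\}\subset Z_1\subset\cdots$, adding one edge at a time. Their largest eigenvalues $\mu_n$ increase from $0$ to $2d-2$ in steps of at most one. The second eigenvalue of $Z_n$ is at most $\mu_{n-1}$, because adding an edge is a perturbation with one positive eigenvalue. Take $n=0$ if $E_0<2$. Otherwise, excluding countably many energies, take $n$ with $\mu_{n-1}<E_0-2<\mu_n$. Then $E_0-\mu_n=2\cos\kappa$ with $\kappa\in(0,\pi)$, while $E_0-\mu>2$ for all other eigenvalues $\mu$ of $Z_n$. We also exclude the energies with $\kappa/\pi$ rational.

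Consider the bead $[1,\ell]\times Z_n$, and let $\ell\to\infty$ so that $(\ell+1)\kappa\to\vartheta\in(0,\pi)$ modulo $\pi$. Separation of variables gives
\[
a=a'\to\sigma+\tau\cot\vartheta,\qquad b^2\to\tau^2/\sin^2\vartheta .
\]
Here $\sigma\in\bbR$ does not depend on $\vartheta$, and $\tau>0$ is $\sin\kappa$ times the square of the normalized Perron vector of $Z_n$ at $0$. By \eqref{mob}, the maps of these beads converge to
\[
m\mapsto\sigma+\tau\tan\Big(\arctan\frac{\sigma-1/m}{\tau}-\vartheta\Big).
\]
As $\vartheta$ varies, the images of $\mathcal V$ under these maps cover the circle. By compactness, and after shrinking $I_0$, there are finitely many beads whose images of $\mathcal V$ cover the circle for every $E\in I_0$.

{\bf Step 3.} Fix one energy in $I'$. Put a suitable bead from Step 2 in front of a graph from Step 1 with $k=\log_2N+O(1)$. This produces a value within $1/N$ of the midpoint of $\cA_j$. By the Lipschitz bound, the value stays in $\cA_j$ throughout $I'$ if $N$ is large. We add one more vertex in front and translate it to the origin. The result has at most $2C_1\log_2N$ vertices for large $N$.
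\end{proof}

\section{Decay of the Conductance of a Bar}

\begin{hypothesis}\label{hyp}
The set $D\subset\bbZ^d$ meets $\{1\leq x_1\leq L\}$ exactly in the bar $[1,L]\times\Sigma$, where $\Sigma\subset\bbZ^{d-1}$ is a cube with $n=W^{d-1}$ sites. The functions $V:D\to\bbR$ and $\Gamma:D\to[0,\infty)$ are deterministic, bounded, and vanish on the bar.
\end{hypothesis}

For finite $D$ and $H=A^D_\omega+V$, the \emph{conductance} is $g(E):=T(0,L)$. By Lemma \ref{cut}, $g\leq n$.

\begin{theorem}\label{bar}
For every compact interval $I\subset\cO$ there are $c,C>0$, depending only on $d,p,I$, such that under Hypothesis \ref{hyp}, with $D$ finite,
\[
\int_I\bbE\,g(E)\,dE\leq Cn\,L^{-c}.
\]
If $d=2$, then $c$ depends only on $p$.
\end{theorem}

\begin{proof}
Let $w$ be as in Theorem \ref{gadget}. If $W\leq2w$, the bar is disconnected except with probability exponentially small in $L$. So we assume that $W>2w$, and that $L$ is large. We discard the finitely many $E$ that are eigenvalues of $A^D_\omega+V$ for some $\omega$. By the remark on kernels in Section 2, all inverses below then exist.

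Let $N=\lfloor L^\varepsilon\rfloor$, with $\varepsilon>0$ fixed in Step 1, and put
\[
\ell=\lceil C_0\log N\rceil,\qquad \alpha=N^{1/2}/L,\qquad r=\lfloor LN^{-1/100}\rfloor,\qquad R=N^{1/10}.
\]
The symbol $\lesssim$ hides constants and powers of $\log L$ that depend only on $d,p,I$. Divide $I$ into intervals $I'$ of equal length $\delta\in[N^{-2}/2,N^{-2}]$. On each $I'$ we use the graphs $X_j$ of Theorem \ref{gadget}, and we write $v_j(E)$ for the potentials they produce at the origin.

{\bf Step 1.} We replace some dangling graphs by ports. Cut the bar by coordinate hyperplanes into boxes, called tiles, with between $2\ell+1$ and $4\ell+1$ sites in the first direction and between $2w+1$ and $4w+1$ sites in the others. Every site of a tile $B$ is the corner of a reflected copy of $[0,\ell]\times[0,w]^{d-1}$ inside $B$. We can thus fix, for each site of $B$, copies of $X_1,\dots,X_N$ in $B$ with the origin at this site.

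Let $\partial B$ be the set of edges of $D$ with exactly one endpoint in $B$. For $e\in\partial B$ write $e=\{x_e,y_e\}$ with $x_e\in B$. We say that $B$ has \emph{door} $e$ and \emph{type} $j$ if $e$ is the only open edge of $\partial B$ and the open cluster of $x_e$ within $B$ is the copy of $X_j$. This event has probability
\[
q_{B,e,j}\geq\min\{p,1-p\}^{|\partial B|+2d\ell}\geq N^{-C_2}.
\]
If $d=2$, then $|\partial B|\leq20\ell$ for large $L$, so $C_2$ depends only on $p$. We fix $\varepsilon=1/(C_2+4d+2)$.

Given $\omega$, we \emph{mark} each tile with door $e$ and type $j$ with probability $\alpha/(Nq_{B,e,j})\leq1/2$, independently of the other tiles. Thus $B$ is marked with door $e$ and type $j$ with probability exactly $\alpha/N$. Let $\xi$ record the marks and the states of all edges, except those with both endpoints in the same marked tile. Given the edges that do not lie within a tile, the tiles are independent. Hence, given $\xi$, the types of the marked tiles are independent and uniform on $\{1,\dots,N\}$.

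In each marked tile, delete all interior edges and set $\Gamma_{x_e}=1$ at the door. The resulting system depends only on $\xi$. From now on $G,S,T,\iota_s$ refer to it. Closing each new port with the value $v_j(E)$, where $j$ is the type of its tile, gives back the scattering matrix of $\omega$. Let $f(x)=\min\{1,\max\{0,x_1/L\}\}$. For the original system $Q=g$. The expected number of marked tiles is at most $2d\alpha nL$. Applying Lemma \ref{close} to the new ports one at a time, we get
\begin{equation}\label{s1}
\bbE\,g(E)\leq\bbE\,Q(S)+32d\,nN^{-1/2},\qquad E\in I'.
\end{equation}

{\bf Step 2.} By Lemma \ref{cut},
\[
\sum_{f_j<f_k}|S_{jk}|^2(f_k-f_j)=\frac1L\sum_{s=0}^{L-1}T(s,s)\leq n .
\]
So the pairs with $f_k-f_j\leq3r/L$ contribute at most $3nr/L$ to $Q(S)$. Any other pair satisfies $j_1\leq s$ and $k_1>s+r$ for some multiple $s$ of $r$ in $[0,L-r]$. Therefore
\begin{equation}\label{s2}
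Q(S)\leq3nN^{-1/100}+\sum_{s\in r\bbZ\cap[0,L-r]}T(s,s+r).
\end{equation}
Fix such an $s$ and write $\iota=\iota_s$. Below, $B$ ranges over the tiles that meet the middle half of the slab $\{s<x_1\leq s+r\}$. They lie in this slab together with their neighbors. Averaging \eqref{flux} over $u$ gives
\begin{equation}\label{s3}
T(s,s+r)\lesssim\frac1r\sum_B\sum_{x\in B}\min\{1,\iota(x)\}.
\end{equation}
Call $B$ \emph{free} if neither $B$ nor any of the at most $2d$ tiles adjacent to it is marked. For free $B$, let $G^B$ be the resolvent after all edges touching $B$ are deleted, and let $B^+$ be $B$ together with the sites $y_e$. Call $B$ \emph{good} if it is free and $\|G(E)\|_{B^+},\|G^B(E)\|_{B^+}\leq R$. Note that $|B^+|,|\partial B|\lesssim1$.

{\bf Step 3.} We show that
\begin{equation}\label{s4}
\bbE\sum_{B\text{ good}}\ \sum_{x\in B}\iota(x)\lesssim R^4n/\alpha .
\end{equation}
For free $B$ and $e\in\partial B$, let $\xi^{B,e}$ be obtained from $\xi$ by making $B$ a marked tile with door $e$. Let $G^{B,e}$ and $\iota^{B,e}$ refer to $\xi^{B,e}$. The ports $j$ with $j_1\leq s$ are the same for $\xi$ and $\xi^{B,e}$. For such $j$ and for $x\in B$, the resolvent identity gives
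\[
G(x,j)=-\sum_{e\in\partial B\text{ open}}G(x,x_e)\,G^B(y_e,j).
\]
The function $\psi=G^{B,e}\delta_j$ satisfies both $\psi(y_e)=(E+i)\psi(x_e)$ and $\psi(y_e)=G^B(y_e,j)-G^B(y_e,y_e)\psi(x_e)$. Hence
\[
G^B(y_e,j)=\big(E+i+G^B(y_e,y_e)\big)\,G^{B,e}(x_e,j).
\]
Consequently, for good $B$,
\begin{equation}\label{s5}
\sum_{x\in B}\iota(x)\lesssim R^4\sum_{e\in\partial B}\iota^{B,e}(x_e).
\end{equation}

Let $\xi'$ be a possible value of $\xi^{B,e}$. Let $\mathcal E$ be the event that $\xi$ agrees with $\xi'$ on the marks of all tiles other than $B$ and its neighbors, and that $\omega$ agrees with $\xi'$ on all edges recorded by $\xi'$ that do not touch $B$. This event is independent of the edges touching $B$ and of the mark of $B$. Given $\mathcal E$, the tile $B$ is therefore marked with door $e$ with probability $\alpha$, and its neighbors are then all unmarked with probability at least $2^{-2d}$. Thus
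\[
\bbP(B\text{ is free},\ \xi^{B,e}=\xi')\leq\bbP(\mathcal E)\leq4^d\alpha^{-1}\,\bbP(\xi=\xi').
\]
Summing over $\xi'$, $B$ and $e$, we obtain
\[
\bbE\sum_{B\text{ free}}\sum_{e\in\partial B}\iota^{B,e}(x_e)\leq\frac{4^d}\alpha\,\bbE\sum_{k_1>s}\Gamma_k\,\iota(k)=\frac{4^{d-1}}\alpha\,\bbE\,T(s,s)\leq\frac{4^{d-1}n}{\alpha}.
\]
Together with \eqref{s5}, this proves \eqref{s4}.

{\bf Step 4.} We show that
\begin{equation}\label{s6}
\int_I\bbP(B\text{ is not good})\,dE\lesssim R^{-1/2}.
\end{equation}
Some care is needed because the law of $\xi$ depends on $I'$. Let $E'$ be the midpoint of $I'$ and $z'=E'+i\delta$. The probability that there is a marked tile within distance $\delta^{-2}$ of $B$ is $\lesssim\alpha\delta^{-2d}\lesssim N^{-1}$. If there is none, then $B$ is free. Moreover, by the resolvent identity and Lemma \ref{avg}$(iii)$, the entries of $G(z')$ and $G^B(z')$ on $B^+$ then differ by at most one from those of the corresponding resolvents $G_\omega(z')$ and $G^B_\omega(z')$ of the original system. Lemma \ref{avg}$(i)$ and Markov's inequality yield
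\[
\int_{I'}\bbP(B\text{ is not good})\,dE\lesssim\frac\delta N+\frac{\delta}{R^{1/2}}\,\bbE\big(1+\|G_\omega(z')\|_{B^+}+\|G_\omega^B(z')\|_{B^+}\big).
\]
The original system does not depend on $I'$. So we can sum over $I'$ with Lemma \ref{avg}$(ii)$, and \eqref{s6} follows.

{\bf Step 5.} By \eqref{s3}, \eqref{s4} and \eqref{s6},
\[
\int_I\bbE\,T(s,s+r)\,dE\lesssim n\Big(\frac{R^4}{\alpha r}+R^{-1/2}\Big)\lesssim nN^{-1/20}.
\]
The sum in \eqref{s2} has $O(N^{1/100})$ terms. Now \eqref{s1} and \eqref{s2} prove the theorem with $c=\varepsilon/100$.
\end{proof}

Next we pass to complex energies and infinite sets. For $\eta>0$ let
\[
g_\eta(E):=4\sum_{j_1\leq0,\ k_1>L}(\Gamma_j+\eta)(\Gamma_k+\eta)\,\big|(A^D_\omega-i\Gamma-E-i\eta)^{-1}(j,k)\big|^2 .
\]

\begin{theorem}\label{complex}
For every compact interval $I\subset\cO$ there are $c,C>0$ as in Theorem \ref{bar} such that under Hypothesis \ref{hyp}, with $D$ finite or infinite,
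\[
\int_I\bbE\,g_\eta(E)\,dE\leq Cn\,(L^{-c}+\eta).
\]
\end{theorem}

\begin{proof}
By strong resolvent convergence and Fatou's lemma we may assume that $D$ is finite. Let $\Pi$ be the projection onto the bar and $\Gamma'=\Gamma+\eta(1-\Pi)$. For $j,k$ outside the bar, the function
\[
z\mapsto(A^D_\omega-i\Gamma'-E-z\Pi)^{-1}(j,k)
\]
is analytic in the upper half-plane, and it is bounded there by unitarity of scattering matrices. Its value at $z=i\eta$ is the Poisson average of its boundary values. By Jensen's inequality,
\[
g_\eta(E)\leq\int_\bbR g^{(t)}(E+t)\,\frac{\eta\,dt}{\pi(t^2+\eta^2)},
\]
where $g^{(t)}$ is the conductance for the absorption $\Gamma'$ and the potential $V=t(1-\Pi)$. Choose $t_0>0$ with $I+[-t_0,t_0]\subset\cO$. For $|t|\leq t_0$ we apply Theorem \ref{bar} on this larger interval, and for $|t|>t_0$ we use $g^{(t)}\leq n$.
\end{proof}

\section{Strips, Wave Packets, and Wedges}

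To prove exponential decay we use a simple fixed-energy multiscale argument in the spirit of \cite{FS}. Write $t_L=t_{L,W}(E)$ and $n=W^{d-1}$.

\begin{lemma}\label{msa}
Let $Y\geq2$, $L\geq Y(\ell+1)+1$, $x>0$ and $M\geq1$. Then for almost every $E$,
\[
\bbP\big(t_L>M^Ye^{-(Y-1)x}\big)\leq Y^2\,\bbP(t_\ell>e^{-x})^2+\rho(E),
\]
where $\rho\geq0$ and $\int_{-2d}^{2d}\rho(E)\,dE\leq CY^3n^2M^{-1/2}$.
\end{lemma}

\begin{proof}
Let $G_J(u,v)$ be the block between the layers $u$ and $v$ of the resolvent on $J\times[1,W]^{d-1}$. For $a\leq u<b\leq L$, the resolvent identity gives
\begin{align*}
\|G_{[a,L]}(u,L)\|&\leq\|G_{[a,L]}(u,b-1)\|\,\|G_{[b,L]}(b,L)\|,\\
\|G_{[a,L]}(a,L)\|&\leq\|G_{[a,u]}(a,u)\|\,\|G_{[a,L]}(u+1,L)\| .
\end{align*}
Fix $Y$ intervals of length $\ell$ in $[2,L-1]$, separated by at least one layer. They carry independent copies of $t_\ell$. Outside an event of probability $Y^2\bbP(t_\ell>e^{-x})^2$, at least $Y-1$ of these copies are at most $e^{-x}$. Using the two inequalities alternately, we bound $t_L$ by the product of these $Y-1$ copies and of $Y$ factors $\|G_{[a,L]}(u,v)\|$. Here $a,u,v$ belong to a deterministic set of at most $4Y+2$ integers. Let $\rho(E)$ be the probability that some factor of this form exceeds $M$. The bound on its integral follows from Lemma \ref{avg}$(i)$.
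\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a compact interval $I\subset\cO$, and let $c$ be valid in Theorems \ref{bar} and \ref{complex}. The exponents obtained below depend only on $c$ and $d$. For $d=2$ they therefore depend only on $p$.

$(i)$ Let $W$ be large, $\beta_0=809/c$ and $\ell_0=\lceil n^{\beta_0}\rceil$. Let $K$ be the restriction of the resolvent on $[1,\ell_0]\times[1,W]^{d-1}$ to the two end layers. Let $\widetilde K$ be the same restriction when $\Gamma=1$ on these layers. Then $1+i\widetilde K=(1-iK)^{-1}$. If $\Pi$ is the projection onto the first layer, it follows that $[\Pi,K]=(1-iK)[\Pi,\widetilde K](1-iK)$. Thus
\[
t_{\ell_0}\leq(1+\|K\|)^2g^{1/2},
\]
where $g$ is the conductance of the bar between the end layers. By Lemma \ref{avg}$(i)$ and Theorem \ref{bar}, the set of $(E,\omega)$ with $E\in I$ and $\|K\|>n^{20}$ or $g>n^{-800}$ has measure at most $Cn^{-8}$. Hence
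\begin{equation}\label{init}
\bbP(t_{\ell_0}>n^{-320})\leq n^{-4}
\end{equation}
for $E\in I$ outside a set of measure $Cn^{-4}$.

Define
\[
Y_k=2^{k+3},\quad \ell_{k+1}=Y_k(\ell_k+1)+1,\quad x_0=320\log n,\quad x_{k+1}=(Y_k-2)x_k,
\]
and put $p_k=\bbP(t_{\ell_k}>e^{-x_k})$ and $M_k=e^{x_k/Y_k}\geq n^{40\cdot3^k}$. For $\ell_{k+1}\leq L<\ell_{k+2}$, apply Lemma \ref{msa} with $\ell_k,x_k,M_k$ and $Y=\lfloor(L-1)/(\ell_k+1)\rfloor$. Since $Y_k\leq Y\leq C4^k$, we get
\begin{equation}\label{rec}
\bbP\big(t_L>e^{-(Y-1-Y/Y_k)x_k}\big)\leq Y^2p_k^2+\rho_L(E),\qquad\int_I\rho_L\,dE\leq C\,64^kn^{2-20\cdot3^k}.
\end{equation}
Outside a set of energies of measure $Cn^{-8}$ we have $\rho_{\ell_{k+1}}(E)\leq n^{-10\cdot3^k}$ for all $k$. For $L=\ell_{k+1}$, \eqref{rec} then reads $p_{k+1}\leq Y_k^2p_k^2+n^{-10\cdot3^k}$. Starting from \eqref{init}, induction gives $p_k\leq n^{-2^k-k-3}$.

We have $\log\ell_{k+2}\leq\beta_0\log n+O(k^2+1)$. So there is $k_0=k_0(\beta_0)$ such that $\ell_{k+2}^5\leq n^{2^k}$ for $k\geq k_0$. For $L\geq\ell_{k_0+1}$ it follows that $Y^2p_k^2\leq L^{-2}$ and $\int_I\rho_L\,dE\leq L^{-5}$. Outside a further set of measure $n^{-2}$, the right-hand side of the first inequality in \eqref{rec} is therefore at most $1/L$ for all these $L$. Since $\prod_k(Y_k-2)/(Y_k+1)>0$, the ratio $x_k/(\ell_k+1)$ is at least a constant times $x_0/\ell_0$. Hence, for large $W$,
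\[
(Y-1-Y/Y_k)\,x_k\geq\tfrac34Yx_k\geq L/\ell_0,\qquad\ell_{k_0+1}\leq n^{\beta_0+1}.
\]
This proves the asserted bound with $\beta=(d-1)(\beta_0+1)$, for all $E\in I$ outside a set of measure $CW^{-2}$. The Borel--Cantelli lemma and a countable covering of $\cO$ by intervals $I$ give $(i)$.

$(ii)$ Apply Theorem \ref{complex} with $D=\bbZ\times\Sigma$ and $\Gamma=0$, divide by $n$, and let $W\to\infty$. By Lemma \ref{avg}$(iii)$, which holds equally on infinite sets, the resolvent entries far from the boundary converge uniformly to those of $G=(A_\omega-E-i\eta)^{-1}$. Translation invariance and Fatou's lemma give
\[
\eta^2\int_I\sum_y(y_1-L)_+\,\bbE|G(0,y)|^2dE\leq C(L^{-c}+\eta).
\]
Also $\eta\int_\bbR\sum_y|G(0,y)|^2dE=\pi$. Let $\eta=1/T$, $\theta=1/(1+c)$ and $L=\lceil T^\theta\rceil$. By lattice symmetry, for every $x\in\bbZ^d$,
\begin{equation}\label{mom}
\eta\int_I\sum_y|y|\,\bbE|G(y,x)|^2dE\leq C(T^\theta+|x|).
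\end{equation}
By a partition of unity we may assume that $\chi$ is supported in the interior of $I$. By Plancherel's theorem, the quantity in $(ii)$ equals
\[
\frac\eta\pi\int_\bbR\sum_y|y|\,\bbE\big|\langle\delta_y,G\chi(A_\omega)\delta_0\rangle\big|^2dE .
\]
Polynomial approximation shows that the kernel of a smooth function of $A_\omega$ decays faster than any power, uniformly in $\omega$. For $E\notin I$, each derivative of $\lambda\mapsto\chi(\lambda)/(\lambda-E-i\eta)$ is $O((1+|E|)^{-1})$, so these energies contribute $O(\eta)$. For $E\in I$ we expand $\chi(A_\omega)\delta_0$ in the basis $\delta_x$, with coefficients $O((1+|x|)^{-d-2})$. The triangle inequality and \eqref{mom} then give the bound $CT^\theta$.

$(iii)$ Let $0<\gamma<c/(1+c)$, and fix a site $o$ of the wedge. For large $X$, the columns $X\leq x_1\leq2X$ have heights $O(X^\gamma)$, and these heights are nondecreasing. So they contain a bar with $n=O(X^\gamma)$ whose length $L$ is at least a constant times $X^{1-\gamma}$. Note that $nL^{-c}\to0$ as $X\to\infty$. We apply Theorem \ref{complex} to this bar, with $\Gamma$ the indicator function of $o$.

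Let $m(z)=(A_\omega^D-z)^{-1}(o,o)$ and $\widetilde G=(A^D_\omega-i\Gamma-z)^{-1}$, where $z=E+i\eta$. Then $\widetilde G(o,o)=m/(1-im)$, and
\[
\eta\sum_{k\in D}|\widetilde G(o,k)|^2=\Im\widetilde G(o,o)-|\widetilde G(o,o)|^2=\frac{\Im m}{|1-im|^2}.
\]
All but finitely many sites $k$ lie to the right of the bar. For almost every $E$, each $\widetilde G(o,k)$ has a finite limit as $\eta\downarrow0$, so the remaining sites do not contribute in the limit. By Fatou's lemma,
\[
\int_I\bbE\,\frac{\Im m(E+i0)}{|1-im(E+i0)|^2}\,dE\leq\liminf_{\eta\downarrow0}\int_I\bbE\,g_\eta(E)\,dE\leq CnL^{-c}.
\]
Letting $X\to\infty$, we find that almost surely $\Im m(E+i0)=0$ for almost every $E\in I$. Countably many intervals $I$ cover $[-4,4]$ up to a countable set, and there are countably many sites $o$. Hence, almost surely, $A^D_\omega$ has no absolutely continuous spectrum.
\end{proof}

\end{document}
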